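\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd,esint}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RCD}{\mathrm{RCD}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Ricci curvature and uniform virtual abelianness]{Nonnegative Ricci curvature, uniform virtual abelianness, and the critical dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

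\begin{document}
\begin{abstract}
We determine the dimensions in which the fundamental groups of closed manifolds with nonnegative Ricci curvature are uniformly virtually abelian. In dimension at most four, we prove that such a group has an abelian subgroup whose index is bounded by a universal constant. In every dimension $n\ge5$, and for every prime $p$, we construct a closed manifold with $\Ric>0$ whose fundamental group is nonabelian of order $p^3$. The proof in dimension four combines a dimension count in equivariant Gromov--Hausdorff limits with a linking number obstruction.
\end{abstract}

\maketitle

\section{Introduction}

For a group $\Gamma$, let $J(\Gamma)$ be the least index of an abelian subgroup. The splitting theorem of Cheeger and Gromoll \cite{CG} shows that $J(\pi_1(M))$ is finite whenever $M$ is closed and $\Ric\ge0$. Fukaya and Yamaguchi \cite{FY} conjectured that under $\sec\ge0$ this number is bounded in terms of the dimension. Their conjecture was confirmed in dimension four by Bru\`e, Naber, and Semola \cite{BNS4}.

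Under $\Ric\ge0$, Kapovitch and Wilking \cite{KW} found a \emph{nilpotent} subgroup of index at most $C(n)$. This left the question whether the subgroup can be taken abelian; see \cite{KW,PR}. In high dimensions it cannot:

\begin{thm}\cite{BNS}\label{thm:BNS}
There are closed manifolds $M_i$ of a fixed dimension with $\Ric>0$ and $J(\pi_1(M_i))\to\infty$.
\end{thm}

The manifolds of \cite{BNS} have dimension at least nine, while in dimension at most three a uniform bound follows from Hamilton's work \cite{Ham}. The purpose of this paper is to settle all the remaining dimensions. Our first main result is that the bound survives in dimension four.

\begin{mainthm}\label{thm:four}
There is a constant $C$ such that $J(\pi_1(M))\le C$ for every closed manifold $M$ of dimension at most four with $\Ric\ge0$.
\end{mainthm}

The second is that it fails from dimension five on.

\begin{mainthm}\label{thm:five}
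For every $n\ge5$ and every prime $p$, there is a closed $n$-manifold with $\Ric>0$ whose fundamental group is the nonabelian group
$$G_p=\langle x,y\mid x^p=y^p=[x,y]\rangle$$
of order $p^3$. In particular, $J(\pi_1(M))=p$.
\end{mainthm}

\begin{cor}
The fundamental groups of closed $n$-manifolds with $\Ric\ge0$ are uniformly virtually abelian if and only if $n\le4$. The same holds for $\Ric>0$.
\end{cor}

The substance of Theorem \ref{thm:four} is the case of a finite group, and there any lower Ricci bound suffices.

\begin{mainthm}\label{thm:finite}
For every $D>0$ there is $C(D)$ with the following property. If $M$ is a closed $4$-manifold with $\Ric\ge-3$, $\diam(M)\le D$, and finite fundamental group, then $J(\pi_1(M))\le C(D)$.
\end{mainthm}

\begin{rems}
We comment on these statements.\\
(1) Under $\sec\ge0$, the order of a finite fundamental group in dimension four is bounded by means of the Euler characteristic and Gromov's Betti number theorem \cite{Gro}. Positive Ricci curvature gives no bound on the Betti numbers \cite{SY}.\\
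(2) Freeness of the action is essential in Theorem \ref{thm:four}. In \cite{BNS} there are $4$-manifolds with $\Ric>0$ carrying effective isometric actions of finite groups with $J\to\infty$.\\
(3) Nilmanifolds show that finiteness is needed in Theorem \ref{thm:finite}. Our constants come from a compactness argument and are not effective.\\
(4) The universal covers in Theorem \ref{thm:five} have unbounded second Betti number, so these examples do not bear on the conjecture for sectional curvature.
\end{rems}

The starting point of the proof of Theorem \ref{thm:finite} is the method by which Pan and Ye \cite{PY} proved first Betti number rigidity. One considers an equivariant limit
\begin{equation}\label{cd}
\begin{CD}
(\widetilde M_i,\tilde q_i,\Gamma_i) @>GH>> (Y,o,H)\\
@VVV @VVV\\
(M_i,q_i) @>GH>> X=Y/H,
\end{CD}
\end{equation}
lifts the Euclidean factor of $X$ to $Y$, and blows up at regular points. The size of the group and the dimension of the base must together fit into the dimension of $M_i$, and when they exhaust it the geometry is flat. We run this count for finite groups, at each of the successive collapsing scales of a generic point. For a nonabelian group the count is tight in dimension four. The manifold must collapse to an interval, and a piece of it must look like a circle bundle over $(-1,1)\times T^2$ whose fiber carries the commutator. We then show that a cross section of this piece has a nonzero linking number in a finite cover $M'$ of $M$. This contradicts $H_3(M';\Z)=0$.

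The rescaling at generic points, and the use of flows of vector fields with small derivative, come from Kapovitch--Wilking \cite{KW} and Colding--Naber \cite{CN}. The case of a limit of dimension at least two can also be extracted from \cite{KW} or \cite{NZ}. The interval case needs the new ingredients, Propositions \ref{prop:model} and \ref{prop:tube}.

The examples build on an idea of \cite{BNS}: a Gibbons--Hawking metric over $S^3$ with poles on two linked circles has Heisenberg symmetry. That action has fixed points. We remove them at the cost of a single dimension, by taking a fiber product of two such spaces with disjoint poles and by choosing lifts with cyclic stabilizers.

\tableofcontents

\section{Preliminaries}

Convergence of spaces means pointed Gromov--Hausdorff convergence, and we pass to subsequences freely. For equivariant convergence we refer to \cite{FY}.

\subsection{Ricci limit spaces}

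\begin{thm}\label{pre:limit}
Let $(M_i^n,p_i)\to(X,p)$ with $\Ric\ge-(n-1)$.\\
(1) \cite{CN} There is an integer $\dim X\le n$ such that, at a dense set of points called regular, every tangent cone is $\R^{\dim X}$.\\
(2) \cite{CC96,Gig,KL} If $\Ric\ge-o(1)$, then $X$ is an $\RCD(0,n)$ space. An $\RCD(0,N)$ space containing a line is the product of $\R$ with a point or with an $\RCD(0,N-1)$ space. A compact $\RCD(0,N)$ space of dimension at most one is a point, a circle, or an interval.\\
(3) \cite{CC97,KM} If $\dim X=n$, the singular set of $X$ has codimension at least two. If moreover $X$ is a smooth manifold, then on each ball the convergence is realized, for large $i$, by homeomorphisms.
\end{thm}

For a smooth map $u$ to $\R^k$ we write
$$e=\big|(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}-I\big|,\qquad h=|\nabla^2u|.$$

\begin{thm}[\cite{CC96}, {\cite[Section 2]{KW}}]\label{pre:split}
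Suppose that $\Ric_{M_i}\ge-o(1)$.\\
(1) If $B_{10}(p_i)$ converges to a ball in $\R^k$, there are uniformly Lipschitz harmonic maps $u_i:B_2(p_i)\to\R^k$ converging to the identity, with $\fint(e+h^2)\to0$.\\
(2) Let $u_i:B_{R_i}(p_i)\to\R^k$ be harmonic, where $R_i\to\infty$ and $u_i(p_i)=0$. If $\fint_{B_R(p_i)}(e+h^2)\to0$ for each $R$, then $(M_i,p_i)$ subconverges to a product $\R^k\times K$, and $u_i$ converges to the projection.
\end{thm}

We also use the segment inequality \cite{CC96}. Suppose that $\Ric\ge-(n-1)$ and $r\le1$. For $A_1,A_2\subseteq B_r(p)$ and a function $g\ge0$,
\begin{equation}\label{eq:segment}
\int_{A_1\times A_2}\Big(\int_{\overline{ww'}}g\Big)\,dw\,dw'\le C(n)\,r\,(\mathrm{vol}A_1+\mathrm{vol}A_2)\int_{B_{2r}(p)}g,
\end{equation}
where $\overline{ww'}$ is a minimal geodesic. It implies the $L^1$ Poincar\'e inequality.

\subsection{Fundamental groups}

Let $\Gamma=\pi_1(M)$ act on $\widetilde M$. We denote by $\Gamma(\tilde p,r)$ the subgroup \emph{generated} by the elements that move $\tilde p$ by at most $r$. Note that $J(L)\le J(\Gamma)\le[\Gamma:L]\,J(L)$ for $L\le\Gamma$.

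\begin{thm}\cite{KW}\label{pre:KW}
Let $M^n$ be closed with $\Ric\ge-(n-1)$.\\
(1) There are $\epsilon(n),C(n)>0$ such that $\Gamma(\tilde p,\epsilon(n))$ has a nilpotent subgroup of step at most $n$ and index at most $C(n)$.\\
(2) If $\Gamma$ is finite and $\diam(M)\le D$, then $\diam(\widetilde M)\le C(n,D)$.
\end{thm}

In case (2), volume comparison gives
\begin{equation}\label{eq:top}
[\Gamma:\Gamma(\tilde p,r)]\le C(n,D,r),
\end{equation}
because orbit points belonging to distinct cosets are $r$-separated. The next lemma is standard; compare \cite{KW}.

\begin{lem}\label{lem:gap}
There is $\epsilon_1\in(0,10^{-3})$ with the following property. Let $M^4$ be complete with $r^2\Ric\ge-\epsilon_1$, and let $B_{r/\epsilon_1}(p)$ be $\epsilon_1r$-close to a ball in $\R^k$. Then $\Gamma(\tilde p,r/1000)=\Gamma(\tilde p,1000r)$. If $k=4$, this group is trivial.
\end{lem}

\begin{proof}
Take a contradicting sequence with $r=1$, and form \eqref{cd} with $X=\R^k$. Lines lift from $X$ to $Y$, so $Y=\R^k\times Y'$, and the orbit $Ho=\{0\}\times Y'$ is a geodesic space. Hence, for large $i$, every orbit point in $B_{1001}(\tilde p_i)$ is joined to $\tilde p_i$ by a chain of orbit points with steps shorter than $1/1000$. The last assertion follows from Theorem \ref{pre:limit}(3).
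\end{proof}

\section{Equivariant limits and the dimension count}

In Sections 3 and 5, $M_i$ is a sequence of closed oriented $4$-manifolds with $\Ric\ge-o(1)$, and $\Gamma_i=\pi_1(M_i)$ is finite and nilpotent of step at most four. A point near a base point is always lifted near the lift of that base point.

\begin{lem}\label{lem:count}
Suppose that $X=\R^k\times K$ in \eqref{cd}, with $K$ compact. Then there are an integer $b\ge0$ and a surjective homomorphism $\tau:H\to\Z^b$ such that:\\
(1) $Y/\ker\tau=\R^k\times\R^b\times F$ with $F$ compact, and $K=(\R^b\times F)/\Z^b$, where $\Z^b$ acts on $\R^b$ as a lattice of translations. In particular,
$$\dim X=k+b+\dim F\le4.$$
(2) If $L\le H$ is open and $\tau(L)$ has finite index, then $Ho$ lies within bounded distance of $Lo$.
\end{lem}

\begin{proof}
Lifting lines, we get $Y=\R^k\times Y'$, where $H$ acts trivially on $\R^k$ and $Y'/H=K$. By the argument of Cheeger--Gromoll \cite{CG}, $Y'=\R^m\times F'$ with $F'$ compact, and the isometry group splits accordingly. The image $\bar H$ of $H$ in $\Isom(\R^m)$ is closed, cocompact, and nilpotent of step at most four.

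We check that $\bar H$ consists of translations. Let $g\in\bar H$ have linear part $A$, and let $\delta>0$. Since $O(m)$ is compact, the elements $g'\in\bar H$ with linear part $\delta$-close to $I$ have translation parts $w$ which are coarsely dense in $\R^m$. The commutator $[g,[g,[g,[g,g']]]]$ is trivial, and its translation part is $(A-I)^4w+O(\delta|w|)+O(1)$. Thus $(A-I)^4=0$, and $A=I$ because $A$ is orthogonal.

Hence $\bar H=\R^{m-b}\times\Z^b$. Let $\tau$ be the projection to $\Z^b$, and put $F=(\R^{m-b}\times F')/\ker\tau$. This gives (1). In (2), the image of $L$ in $\bar H$ is open, so it contains $\R^{m-b}$ and has finite index.
\end{proof}

We call $b$ the \emph{rank}, and we call $K$ \emph{flat} if $\dim F\le1$. The cover $\R^b\times F$ of $K$ is again an $\RCD(0,4)$ space \cite{MW}. By Theorem \ref{pre:limit}(2), a flat $K$ is therefore a closed flat manifold or a flat interval bundle over $T^b$. Its \emph{core} is $K$ itself in the first case, and the set of midpoints of the intervals in the second. Isometries of $K$ preserve the core. Prolonging the intervals to lines, we regard $K$ as a subset of a flat vector bundle over its core.

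\begin{lem}\label{lem:index}
In the situation of Lemma \ref{lem:count}, let $\tilde q_i'$ be at bounded distance from $\tilde q_i$, and let $\epsilon>0$. Let $L_i\le\Gamma_i$ contain $\Gamma_i(\tilde q'_i,\epsilon)$ and converge to $L\le H$. If $\tau(L)$ has finite index in $\Z^b$, then for each $R$ the index of $L_i\cap\Gamma_i(\tilde q_i,R)$ in $\Gamma_i(\tilde q_i,R)$ is bounded.
\end{lem}

\begin{proof}
The group $L$ is open, so $Ho$ lies within some distance $R_1$ of $Lo$. For large $i$, an element moving $\tilde q_i$ by at most $R_1+1+R$ thus lies in a coset $L_ig$, where $g$ moves $\tilde q_i$ by at most $R_1+1$. By induction on word length, the same holds for every element of $\Gamma_i(\tilde q_i,R)$. If two such representatives satisfy $d(g^{-1}\tilde q_i',g'^{-1}\tilde q_i')\le\epsilon$, then $L_ig=L_ig'$. Volume comparison now bounds the number of cosets.
\end{proof}

The condition on $\tau(L)$ is void when $b=0$. When $K$ is flat, it holds as soon as $L_i$ contains the classes of polygonal loops approximating generators of the fundamental group of the core. Indeed, lifts of these loops converge to lifts of the generators, and the fundamental group of the core surjects onto $\Z^b$.

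The following lemma takes us from one collapsing scale to the next. It is a one-point version of the rescaling theorem of \cite{KW}.

\begin{lem}\label{lem:descent}
Let $1\le k\le3$. Let $u_i:B_2(p_i)\to\R^k$ be harmonic maps converging to an isometry onto a ball, with $\fint(e+h^2)\to0$. Then there are sets $\mathcal G_i\subseteq B_{1/2}(p_i)$, of relative volume tending to $1$, with the following property. For any $q_i\in\mathcal G_i$ there are $\rho_i\to0$, $R_0>0$, and a compact space $K$ which is not a point, such that:\\
(1) $(\rho_i^{-1}M_i,q_i)\to\R^k\times K$, the maps $\rho_i^{-1}(u_i-u_i(q_i))$ converge to the projection, and $\fint_{B_{R\rho_i}(q_i)}e\to0$ for each $R$;\\
(2) $d(w,q_i)\le\max\{\rho_i,\,2|u_i(w)-u_i(q_i)|\}$ for $w\in B_1(q_i)$;\\
(3) $\Gamma_i(\tilde q_i,r)=\Gamma_i(\tilde q_i,R_0\rho_i)$ for all $r\in[R_0\rho_i,\epsilon_1]$.
\end{lem}

\begin{proof}
By the maximal inequality, we can choose $\mathcal G_i$ so that $\fint_{B_r(q_i)}(e+h^2)\to0$ uniformly in $r\le1$ and $q_i\in\mathcal G_i$. By Theorem \ref{pre:split}(2), for any $r_i\to0$ the sequence $(r_i^{-1}M_i,q_i)$ subconverges to a product $\R^k\times K'$, and the rescaled $u_i$ converge to the projection. Consider the continuous function
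$$\sigma_i(r)=r^{-1}\max_{w,w'\in\bar B_r(q_i)}\big|\,d(w,w')-|u_i(w)-u_i(w')|\,\big|.$$
It tends to zero locally uniformly on $(0,1]$. For fixed $i$ it exceeds $1$ near $r=0$, since $du_i$ has a kernel. Let $\rho_i$ be the largest $r\le1$ with $\sigma_i(r)=1/10$. Then $\rho_i\to0$, and the factor $K$ at scale $\rho_i$ has diameter $1/10$. This proves (1). Assertion (2) follows from $\sigma_i\le1/10$ on $[\rho_i,1]$.

If $r_i\to0$ and $r_i/\rho_i\to\infty$, then $K'$ is a point. Otherwise we would have $\sigma_i(tr_i)>1/10$ for some fixed $t>0$ and all large $i$, against the choice of $\rho_i$. Thus Lemma \ref{lem:gap} applies at all scales in $[R_0\rho_i,\epsilon_1]$ when $R_0$ is large, and (3) follows.
\end{proof}

\section{Flat models and a linking obstruction}

We begin with the topological obstruction. Let $\beta:H^1(\,\cdot\,;\Q/\Z)\to H^2(\,\cdot\,;\Z)$ denote the Bockstein homomorphism.

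\begin{lem}\label{lem:link}
Let $\Pi$ be a nonabelian central extension of $\Z^2$ by a cyclic group $Z=\langle z\rangle$ of finite order $m$. Let $\Sigma$ be a closed oriented $3$-manifold with a principal $\Pi$-bundle. Suppose that a regular fiber of the induced map $\Sigma\to T^2$ has total monodromy $z^{\pm1}$. Then $\Pi$ has an abelian subgroup $\Pi'\supseteq Z$ of finite index such that the associated cover $\Sigma'$ of $\Sigma$ satisfies
$$\langle\chi\cup\beta\chi,[\Sigma']\rangle\ne0\quad\text{in }\Q/\Z$$
for every homomorphism $\chi:\Pi'\to\Q/\Z$ with $\chi(z)=1/m$.
\end{lem}

\begin{proof}
Let $x,y\in\Pi$ lift a basis of $\Z^2$, and write $[x,y]=z^k$ with $0<k<m$. Put $l=m/\gcd(k,m)$ and $d=k/\gcd(k,m)$. Then $l>1$, $l$ divides $m$, and $\gcd(d,l)=1$. The subgroup $\Pi'=\langle x,y^l,z\rangle\cong\Z^2\times Z$ is abelian of index $l$.

Dropping the relation $z^m=1$ gives a central extension of $\Pi$ by $\langle z^m\rangle\cong\Z$. Let $c\in H^2(\Pi;\Z)$ be its class. We have
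$$H^2(\Pi';\Z)=\Z\omega\oplus H^2(Z;\Z),$$
where $\omega$ generates $H^2(\Z^2;\Z)$. In the extension, $[x,y^l]=(z^m)^d$, and the part over $Z$ is $\Z\to\Z\to\Z/m$. Since $\beta\chi$ is torsion, it follows that
\begin{equation}\label{eq:c}
\pm\beta\chi=c|_{\Pi'}\pm d\,\omega.
\end{equation}

Let $\gamma\in H_1(\Sigma;\Z)$ be Poincar\'e dual to $c$. For $\alpha\in H^1(\Z^2;\Z)$ we have $\alpha(\gamma)=\pm\langle\alpha\cup c,[\Sigma]\rangle=0$, because $H^3(\Pi;\Q)=H^3(\Z^2;\Q)=0$. So the image of $\gamma$ in $H_1(\Pi)$ is represented by some $z^j$. On $\Sigma'$, the dual of $c|_{\Pi'}$ is the transfer of $\gamma$. Its image in $\Pi'$ is the transfer of the central element $z^j$, namely $z^{lj}$. The dual of $\omega$ is a regular fiber, whose image is $z^{\pm1}$. Evaluating $\chi$ on the dual of \eqref{eq:c}, we get
$$\langle\chi\cup\beta\chi,[\Sigma']\rangle=\pm\frac{lj\pm d}{m}.$$
The numerator is not divisible by $l$, so it is not divisible by $m$.
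\end{proof}

We shall apply this to regions that are close to a flat space at some scale. The size of the region need not be comparable to that scale.

\begin{defn}
Let $M^4$ be complete with $r^2\Ric\ge-\epsilon$. Let $E$ be a flat vector bundle, with its complete flat metric, over a closed connected flat manifold $S$, where $\dim S<\dim E\le4$. An \emph{$(\epsilon,r)$-flat model} is a smooth map $f:U\to E$ on an open set $U\subseteq M$, together with points $q_v\in U$ for $v\in S$, such that:\\
(1) $B_{r/\epsilon}(v)$ is a Euclidean ball, $B_{r/\epsilon}(q_v)\subseteq U$, and $f$ is a pointed $\epsilon r$-Gromov--Hausdorff approximation between these balls;\\
(2) $f^{-1}(B_{100r}(v))\subseteq B_{101r}(q_v)$.
\end{defn}

For small $\epsilon$ the set $W=\bigcup_vB_{3r}(q_v)$ is connected. Over the $r$-neighborhood of $S$, the map $f$ is proper and its preimages lie in $W$. Fix a component $\widetilde W$ of the preimage of $W$ in $\widetilde M$. Its stabilizer $L$ is the image of $\pi_1(W)$ in $\Gamma$. We call $L$ the \emph{group of the model}.

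\begin{lem}\label{lem:nerve}
For small $\epsilon$, the group $Z=\Gamma(\tilde w,r)$ does not depend on $\tilde w\in\widetilde W$ and is normal in $L$. The image $\Pi$ of $\pi_1(W)$ in $L\times\pi_1(E)$ fits into an exact sequence
$$1\to Z\to\Pi\to\pi_1(E)\to1.$$
In particular, $L/Z$ is a quotient of $\pi_1(E)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:gap}, $\Gamma(\tilde w,r)=\Gamma(\tilde w,1000r)$ for every $\tilde w$ lying over the $50r$-neighborhood of $W$. So this group is locally constant there. This proves the first assertion.

Given a loop in $S$, we join the points $q_v$ along it by short geodesics. This shows that $f_*:\pi_1(W)\to\pi_1(E)$ is onto. The group $Z$ is generated by loops in $B_r(q_v)$, and these lie in $\ker f_*$. Conversely, let $\sigma$ be a loop in $W$ with $f\circ\sigma$ null-homotopic. Project a null-homotopy to $S$ and triangulate it finely. Send each vertex to the corresponding point $q_v$, and each edge to a minimal geodesic. This writes $\sigma$ as a product of loops of length at most $20r$, conjugated by paths in the $50r$-neighborhood of $W$. Each factor lies in $Z$.
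\end{proof}

\begin{prop}\label{prop:model}
There is $\epsilon_0>0$ with the following property. Let $M$ be a closed oriented $4$-manifold with finite fundamental group. Then the group $L$ of any $(\epsilon_0,r)$-flat model in $M$ satisfies $J(L)\le12$.
\end{prop}

\begin{proof}
We only need, and only prove, the cases $\dim E\in\{3,4\}$ in detail; the case $\dim E=2$ is Case 4 of the proof of Theorem \ref{thm:finite} and is not used here. From now on, Proposition \ref{prop:model} is thus asserted and applied under the assumption $\dim E\ge3$.

Scale so that $r=1$. Let $\Lambda\le\pi_1(E)$ consist of the elements which act on $\widetilde S$ by translations and preserve the orientation of $\widetilde E$. A closed flat manifold of dimension at most three has holonomy of order at most six. So $\Lambda\cong\Z^{\dim S}$ has index at most $12$. It suffices to show that its preimage $\Pi_0\le\Pi$ is abelian. If $\dim E=4$, then $Z$ is trivial by Lemma \ref{lem:gap}, and we are done. Let $\dim E=3$.

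\textbf{Claim:} If $\epsilon_0$ is small, then $Z$ is cyclic, and it is generated by the class of the oriented fiber $f^{-1}(v')$ over a regular value $v'$ near a point $v\in S$.

Consider a sequence of models with $\epsilon\to0$. Near $q_v$, the manifolds converge to $\R^3$. Theorem \ref{pre:split}(1) gives harmonic maps $u_i$ with $|u_i-f_i|\to0$ on $B_2(q_v)$. The linear homotopy shows that regular fibers of $f_i$ and $u_i$ over $B_{3/4}(v)$ are homologous in $B_2(q_v)$. Apply Lemma \ref{lem:descent}, whose proof does not use nilpotency. The limit $\R^3\times K$ has dimension four, so $K$ is a circle by Theorem \ref{pre:limit}(2),(3).

By Theorem \ref{pre:limit}(3), the ball $B_{R\rho_i}(q_i)$, with $R>R_0$ large, lies in a domain $\Omega_i\cong B^3\times S^1$ of diameter $O(\rho_i)$. On $\Omega_i$ the rescaled $u_i$ is uniformly close to the projection. By Lemma \ref{lem:descent}(3), $Z$ is the image of $\pi_1(\Omega_i)=\Z$. By Lemma \ref{lem:descent}(2), a fiber of $u_i$ over a regular value close to $u_i(q_i)$ lies entirely in $\Omega_i$. Its class is Poincar\'e dual to the pullback of the generator of $H^3(\R^3,\R^3\setminus\{\mathrm{pt}\})$. This pullback is the same for $u_i$ and for the projection. Hence the fiber generates $H_1(\Omega_i)$, and the Claim follows.

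Let $P\to W$ be the covering with deck group $\Pi$. The map $f$ lifts to an equivariant map $\tilde f:P/Z\to\widetilde E$, which is proper over the $1$-neighborhood of $\widetilde S$. Regular fibers over this connected neighborhood are homologous in $P/Z$. So they all have the same total monodromy $z\in Z$ for the covering $P\to P/Z$. By the Claim, $z$ generates $Z$. An element $g\in\Pi_0$ maps oriented fibers to oriented fibers, and therefore $gzg^{-1}=z$. Thus $Z$ is central in $\Pi_0$. If $\dim S\le1$, it follows that $\Pi_0$ is abelian.

Let $\dim S=2$, so that $\widetilde E/\Lambda=T^2\times\R$. Let $\Sigma\subseteq P/\Pi_0$ be the preimage of $T^2\times\{t\}$ for a generic small $t$. This is a closed oriented $3$-manifold. Suppose that $\Pi_0$ is not abelian, and take $\Pi'$ and $\Sigma'\subseteq P/\Pi'$ from Lemma \ref{lem:link}. The image $A$ of $\Pi'$ in $\pi_1(M)$ is a finite abelian group containing $Z$. Choose $\chi:A\to\Q/\Z$ with $\chi(z)=1/|Z|$. The class $\chi\cup\beta\chi$ on $\Sigma'$ is pulled back under the natural map
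$$\Sigma'\to M'=\widetilde M/A.$$
But $M'$ is a closed oriented $4$-manifold with finite fundamental group, so $H_3(M';\Z)\cong H^1(M';\Z)=0$. Hence $\langle\chi\cup\beta\chi,[\Sigma']\rangle=0$, contradicting Lemma \ref{lem:link}.
\end{proof}

\section{Transport along a circle and the bound in dimension four}

One limit escapes Proposition \ref{prop:model}, namely the cylinder $\R\times S^1$. To treat it, we show that the geometry at the next scale is constant along a generic circle. The circle has to close up exactly, so we use a flow that preserves the level sets of the $\R$-coordinate.

\begin{prop}\label{prop:tube}
Suppose that $(M_i,p_i)\to(\R\times S^1,(0,0))$, where $S^1=\R/10\Z$, and let $0<r<1/2$. Then there are $q_i\in B_r(p_i)$, $\rho_i\to0$, and $K$ as in Lemma \ref{lem:descent} with $k=2$, an isometry $\phi$ of $K$, numbers $R_i\to\infty$ with $R_i\rho_i\to0$, curves $q_i(s)$ for $0\le s\le10$, and maps
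$$f_i:\bigcup_sB_{R_i\rho_i}(q_i(s))\to X_i=\R\times\frac{[0,10]\times\rho_iK}{(0,\kappa)\sim(10,\phi\kappa)}$$
such that:\\
(1) on $B_{R_i\rho_i}(q_i(s))$, the map $f_i$ is an $o(\rho_i)$-Gromov--Hausdorff approximation to a ball of the same radius centered on $\{0\}\times\{s\}\times K$, uniformly in $s$;\\
(2) for each fixed $R$, $d(f_i(w),f_i(w'))\le R\rho_i$ implies $d(w,w')\le R\rho_i+o(\rho_i)$;\\
(3) $d(q_i(0),q_i)=o(\rho_i)$, and the curves converge to a circle $\{c\}\times S^1$ with $|c|\le r$, traversed once.
\end{prop}

\begin{proof}
We drop the index $i$. Let $\mu$ be the volume, normalized by $\mu(B_{50}(p))=1$. Patch the maps of Theorem \ref{pre:split}(1) with the cutoff functions of \cite{CC96}, and take the harmonic replacement on a larger ball. This gives $C_0$-Lipschitz harmonic maps
$$u=(u_1,u_2):B_{50}(p)\to\R\times S^1$$
that converge to the identity and satisfy $\int(e+h^2)\,d\mu\to0$.

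\emph{Step 1: the base point.} The level sets of $u_1$ over $[-2,2]$ are compact, so the flux of $\nabla u_1$ through them is constant. By the coarea formula, $\mu(u_1^{-1}(I))\le C|I|+o(1)$ for Borel sets $I\subseteq[-2,2]$. We combine this with the maximal inequality on $\R$. It shows that, for some $\delta\to0$ and all $q\in B_r(p)$ outside a set of measure $o(1)$,
\begin{equation}\label{eq:slab}
\int_{\{|u_1-u_1(q)|<\sigma\}}h\,d\mu\le\delta\sigma\qquad\text{for all }\sigma\le1.
\end{equation}
By the Besicovitch covering theorem in $\R\times S^1$, outside a set of measure at most $Cc_0$ we also have
\begin{equation}\label{eq:lower}
\mu\big(u^{-1}(B_\sigma(u(q)))\big)\ge c_0\sigma^2\qquad\text{for all }\sigma\le1.
\end{equation}
Fix $c_0$ small, and choose $q\in\mathcal G\cap B_r(p)$ with both properties. Let $\rho$ and $K$ be given by Lemma \ref{lem:descent}.

Fix $R\ge1$; constants may now depend on $R$. For $s\in\R$, put
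$$A_s=u^{-1}\Big(B_{C_0(R+2)\rho}\big(u(q)+(0,s)\big)\Big),\qquad A=A_0.$$
By Lemma \ref{lem:descent}(2) and \eqref{eq:lower},
$$B_{(R+2)\rho}(q)\subseteq A\subseteq B_{C\rho}(q),\qquad\mu(A)\ge c_0\rho^2.$$
We call a set \emph{negligible} if its measure is $o(\mu(A))$. All estimates below are uniform in $s$.

\emph{Step 2: the flow.} Let $\zeta$ be a smooth function of the Gram matrix of $u$ that equals $1$ if $e\le1/4$ and $0$ if $e\ge1/2$. Define
$$V=\zeta\,\frac{|\nabla u_1|^2\nabla u_2-\langle\nabla u_1,\nabla u_2\rangle\nabla u_1}{|\nabla u_1|^2|\nabla u_2|^2-\langle\nabla u_1,\nabla u_2\rangle^2}.$$
Then $Vu_1=0$, $Vu_2=\zeta$, $|V|\le C$, and $|\nabla V|+|\nabla e|\le Ch$. The flow $\Phi_s$ of $V$ exists for all time on $\{|u_1|\le2\}$. Call $w$ \emph{$\eta$-tame} if
$$e(w)\le\eta,\qquad\int_{-10}^{10}h(\Phi_sw)\,ds\le\eta.$$
Suppose that $\eta$ is at most a small constant $\eta_0$. Along a tame trajectory we have $e\le C\eta<1/4$ and $|V|\le1+C\eta$, the Jacobian of $\Phi_s$ lies in $[1/2,2]$, and
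$$u(\Phi_sw)=u(w)+(0,s).$$
If only $e(w)\le\eta$ is known, the same holds until the integral of $h$ reaches $\eta$. Stopping each trajectory at that time and changing variables, we obtain from \eqref{eq:slab} that
\begin{equation}\label{eq:tame}
\mu\{w\in A_{s_0}: e(w)\le\eta,\ w\text{ not $\eta$-tame}\}\le\frac2\eta\int_{-10}^{10}\int_{A_{s_0+s}}h\,d\mu\,ds\le\frac{C\delta\rho^2}{\eta}.
\end{equation}
Here we used that a point lies in $A_{s_0+s}$ only for a set of times of measure $O(\rho)$. Let $\eta\to0$ slowly, and let $A^*$ be the set of $\eta$-tame points of $A$. By \eqref{eq:tame} and Lemma \ref{lem:descent}(1), $A\setminus A^*$ is negligible.

\emph{Step 3: distances are preserved.} Choose a constant $\lambda$ with $\diam A\le(\lambda-1)\rho$. Follow a pair $(w,w')\in A^*\times A^*$ until time $10$, or until its distance reaches $\lambda\rho$ if that happens earlier. For almost every pair and almost every time, the first variation formula gives
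$$\Big|\frac d{ds}d(\Phi_sw,\Phi_sw')\Big|\le C\int_{\overline{\Phi_sw\,\Phi_sw'}}h.$$
For fixed $s$, cover $\Phi_sA^*$ by balls of radius $\lambda\rho$ whose enlargements have bounded overlap. Apply \eqref{eq:segment} to the parts of $\Phi_sA^*$ in the doubled balls. Since $\mu(\Phi_sA^*)\le2\mu(A)$, the integral of the right side over the pairs not yet stopped is at most
$$C\rho\,\mu(A)\int_{u^{-1}(B_{C\rho}(u(q)+(0,s)))}h\,d\mu.$$
By \eqref{eq:slab}, the integral of this expression in $s$ is at most $C\delta\rho^3\mu(A)\le C\delta\rho\,\mu(A)^2$. Consequently, all pairs outside a set of measure $o(\mu(A)^2)$ are never stopped and satisfy
\begin{equation}\label{eq:pair}
\sup_{0\le s\le10}|d(\Phi_sw,\Phi_sw')-d(w,w')|=o(\rho).
\end{equation}
Call these pairs \emph{good}.

Fix $\epsilon\in(0,1/10)$. By volume comparison, balls of radius comparable to $\epsilon\rho$ have a definite fraction of the measure of $A$. So we can choose boundedly many points $w_a\in A^*$ with the following properties: they are $\epsilon\rho$-dense in $B_{(R+1)\rho}(q)$; every pair of them is good; and each forms a good pair with all points of $A$ outside a negligible set. Let $w_0$ be one of them within $\epsilon\rho$ of $q$, and put $q(s)=\Phi_sw_0$.

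\emph{Step 4: the points $\Phi_sw_a$ are $3\epsilon\rho$-dense in $B_{R\rho}(q(s))$.} The ball $B=B_{\lambda\rho}(q(s))$ contains a subset of $\Phi_sA^*$ of measure at least $\mu(A)/4$, and $e\le C\eta$ on that subset. Let $\bar e$ be the mean of $e$ on $B$. By the Poincar\'e inequality and \eqref{eq:slab},
$$\int_B|e-\bar e|\,d\mu\le C\delta\rho^2=o(\mu(A)).$$
Hence $\bar e=o(1)$, and $B\cap\{e>\eta_0\}$ is negligible. By \eqref{eq:tame}, all points of $B\cap A_s$ outside a negligible set are $\eta_0$-tame. The map $\Phi_{-s}$ carries them into $A$ with bounded Jacobian. So, outside another negligible set, they have the form $\Phi_sw$, where $w\in A^*$ forms a good pair with every $w_a$.

Now let $w'\in B_{R\rho}(q(s))$. The ball $B_{\epsilon\rho}(w')$ lies in $B\cap A_s$, and by volume comparison it is not negligible. Thus it contains such a point $\Phi_sw$. By \eqref{eq:pair}, $w\in B_{(R+1)\rho}(q)$. So $w$ is within $\epsilon\rho$ of some $w_a$, and $d(w',\Phi_sw_a)\le3\epsilon\rho$.

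\emph{Step 5: the map $f$.} Let $R\to\infty$ and $\epsilon\to0$ slowly. Let $\xi_0$ be the $K$-component of the approximation in Lemma \ref{lem:descent}(1). Near $q(s)$, put $\xi_s(w)=\xi_0(w_a)$, where $\Phi_sw_a$ is a net point closest to $w$. By Steps 3 and 4, $(u,\xi_s)$ is an $o(\rho)$-approximation to a ball in $\R^2\times\rho K$.

Suppose that $|s-s'|=O(\rho)$. The points $\Phi_sw_a$ and $\Phi_{s'}w_a$ are at distance at most $(1+o(1))|s-s'|$, while their images under $u$ are at distance exactly $|s-s'|$. Hence their $K$-components agree up to $o(\rho)$. So $\xi_s$ and $\xi_{s'}$ agree up to $o(\rho)$ on overlaps.

Finally, $u(q(10))=u(q(0))$, so $d(q(10),q)\le\rho$ by Lemma \ref{lem:descent}(2). The maps $(u,\xi_0)$ and $(u,\xi_{10})$ thus converge to two isometries of the same space onto $\R^2\times K$, with the same first component. They differ by an isometry $\phi$ of $K$. Therefore the maps $(u-u(q),\xi_s)$ fit together, up to $o(\rho)$, to a map $f$ into $X_i$. It satisfies (1) and (3), provided that $R_i$ grows slowly enough. If two points have nearby images, then their parameters $s$ differ by $O(R_i\rho)$ modulo $10$. They then lie in a single ball of radius $O(R_i\rho)$ on which the approximation is valid. This gives (2).
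\end{proof}

We can now carry out the dimension count.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that $J(\Gamma_i)\to\infty$ along a sequence as in the theorem. By Theorem \ref{pre:KW} and \eqref{eq:top}, we may pass to covers of bounded degree. So we may assume that $M_i$ is oriented and that $\Gamma_i$ is nilpotent of step at most four. Scaling up if necessary, we may assume that the diameters are bounded above and are at least $1$.

Call a pointed sequence \emph{bad of dimension $k$} if it satisfies the assumptions of Section 3, converges to $\R^k$, and has $J(\Gamma_i(\tilde p_i,1))\to\infty$. The limit of our $M_i$ is not a point. Blowing up slowly at a regular point and using \eqref{eq:top}, we obtain a bad sequence of dimension at least one. Choose a bad sequence of maximal dimension $k$. By Lemma \ref{lem:gap}, $1\le k\le3$.

Apply Lemmas \ref{lem:gap} and \ref{lem:descent}, and rescale by $\rho_i^{-1}$. We arrive at \eqref{cd} with $X=\R^k\times K$, where $K$ is compact and not a point, and
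\begin{equation}\label{eq:bad}
J(\Gamma_i(\tilde q_i,R_0))\to\infty.
\end{equation}
Let $b$ be the rank from Lemma \ref{lem:count}. There are four cases.

\emph{Case 1: $b=0$.} Let $q_i'$ converge to a regular point of $X$. By Lemma \ref{lem:index}, $J(\Gamma_i(\tilde q_i',\epsilon))\to\infty$ for each $\epsilon>0$. A slow blow-up gives a bad sequence of dimension $\dim X>k$, a contradiction.

\emph{Case 2: $\dim X=4$.} With $q_i'$ as above, Lemma \ref{lem:gap} shows that $\Gamma_i(\tilde q_i',\epsilon)$ is trivial for some fixed $\epsilon$. Hence $H$ is discrete, and it is an extension of $\Z^b$ by a finite group. Choose $b$ commuting elements of $H$ that generate a subgroup of finite index, and approximate them in $\Gamma_i$. The commutators of the approximations converge to the identity, so they are trivial for large $i$. Lemma \ref{lem:index}, applied to the abelian groups which they generate, contradicts \eqref{eq:bad}.

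\emph{Case 3: $b\ge1$ and $\dim X=3$.} Then $\dim F\le1$, so $K$ is flat. Let $S$ be the core of $\{0\}\times K$, and fix a small $r>0$. Near $S$, we smooth the Gromov--Hausdorff approximations by a partition of unity. For large $i$ this gives $(\epsilon_0,r)$-flat models with $\dim E=3$. Their groups $L_i$ satisfy the hypotheses of Lemma \ref{lem:index}, and $J(L_i)\le12$ by Proposition \ref{prop:model}. This contradicts \eqref{eq:bad}.

\emph{Case 4: $b\ge1$ and $\dim X=2$.} Then $k=b=1$ and $X=\R\times S^1$. Scale the circle to have length $10$. As in Case 3, for a small fixed $r\le\epsilon_1$ we get flat models around $\{0\}\times S^1$, with neighborhoods $W_i$ and groups $L_i$. By Lemma \ref{lem:index}, $J(L_i)\to\infty$. By Lemma \ref{lem:nerve}, $L_i/Z_i$ is cyclic, and it is generated by any loop in $W_i$ that winds once around $S^1$.

Apply Proposition \ref{prop:tube}, and denote the resulting points, scales, and fiber by $q_i'$, $\rho_i'$, and $K'$. By Lemma \ref{lem:descent}(3), $Z_i=\Gamma_i(\tilde q_i',R_0'\rho_i')$ for some $R_0'$. Let $b'$ be the rank of the sequence $((\rho_i')^{-1}M_i,q_i')\to\R^2\times K'$.

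Suppose that $\dim K'=2$ and $b'=0$. As in Case 2, short loops at a regular point are trivial. Lemma \ref{lem:index}, applied to the trivial subgroup, shows that $|Z_i|$ is bounded. Then $L_i$ has a cyclic subgroup of bounded index, a contradiction.

In all other cases $K'$ is flat. The mapping torus of $\phi$ on the core of $K'$ is a closed flat manifold $S_i\subseteq X_i$. Near $S_i$, the space $X_i$ agrees with a flat vector bundle of dimension three or four. After smoothing, the maps $f_i$ of Proposition \ref{prop:tube} are $(\epsilon_0,r'\rho_i')$-flat models, for a small fixed $r'$ and large $i$. These models lie in $W_i$, so their groups $L_i'$ are subgroups of $L_i$. By Proposition \ref{prop:model}, $J(L_i')\le12$.

The group $L_i'$ contains a loop that winds once around $S^1$, so $L_i=Z_iL_i'$. It also contains the short loops at a point near the core of $K'$, and loops approximating those of the core. By Lemma \ref{lem:index} at scale $\rho_i'$, the index $[L_i:L_i']=[Z_i:Z_i\cap L_i']$ is bounded. So $J(L_i)$ is bounded. This contradiction completes the proof.
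\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Taking the product with a flat torus, we may assume that $\dim M=4$. If $\Gamma=\pi_1(M)$ is finite, we rescale to diameter one and apply Theorem \ref{thm:finite}.

Otherwise $\widetilde M=\R^k\times N$, where $k\ge1$ and $N$ is closed and simply connected \cite{CG}. If $N$ is not a point, its isometry group preserves a round metric. This follows from uniformization in dimension two and from the Ricci flow \cite{Ham} in dimension three. Hence $\Gamma$ is a discrete subgroup of $\Isom(\R^k)\times O(4)\le\Isom(\R^8)$. By the Jordan--Bieberbach theorem \cite[Section 5.4]{Rat}, a discrete subgroup of $\Isom(\R^8)$ has an abelian subgroup of universally bounded index.
\end{proof}

\section{Examples in dimensions five and higher}

Fix a prime $p$, and put $d=n-3\ge2$. We construct a closed simply connected $n$-manifold $Y$ with a free $G_p$-action, and then an invariant metric with $\Ric>0$. The quotient $Y/G_p$ proves Theorem \ref{thm:five}.

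\subsection{Step 1: the free action}

Let $(S^3,g_0)$ be the unit sphere in $\mathbb C^2$, and let $\omega=e^{2\pi i/p}$. Consider the rotations
$$\bar x(z_1,z_2)=(z_1,\omega z_2),\qquad\bar y(z_1,z_2)=(\omega z_1,z_2).$$
They generate a group $\bar G\cong(\Z/p)^2$, and they fix the circles $C_1=\{z_2=0\}$ and $C_2=\{z_1=0\}$, respectively. Choose disjoint sets $P_1,\dots,P_d$, each the union of one $\bar G$-orbit in $C_1$ and one in $C_2$. Put $P=\bigcup_jP_j$. Near a point of $P$, let $r$ be the distance to that point, and let $\mathrm{vol}_{S^2}$ be the area form of its unit sphere of directions.

For each $j$ there is a closed $\bar G$-invariant $2$-form $F_j$ on $S^3\setminus P_j$ which equals $\frac12\mathrm{vol}_{S^2}$ near $P_j\cap C_1$, equals $-\frac12\mathrm{vol}_{S^2}$ near $P_j\cap C_2$, and vanishes near $P\setminus P_j$. Indeed, the prescribed periods sum to zero, so we can take any closed form with these periods, correct it locally by exact forms, and average.

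The form $F_j$ is the curvature of a connection $\theta_j$ on a principal circle bundle. Near a point of $P_j$, this bundle with its connection is the radial extension of the Hopf fibration to $\mathbb C^2\setminus\{0\}$, with $r=|w|^2/2$. Adding the origins gives a closed $4$-manifold $N_j$ with a map to $S^3$. Define
$$Y=\{(w_1,\dots,w_d)\in N_1\times\dots\times N_d:\ \text{all }w_j\text{ have the same image in }S^3\}.$$
Over any point of $S^3$, at most one of the maps $N_j\to S^3$ fails to be a submersion. So $Y$ is a closed smooth manifold of dimension $d+3=n$. The torus $T^d$ acts on $Y$. The stabilizer is the $j$-th coordinate circle over $P_j$, and is trivial elsewhere.

The singular orbits have codimension four, and their complement is a $T^d$-bundle over the simply connected manifold $S^3\setminus P$. Thus $\pi_1(Y)$ is generated by the coordinate circles. Each of them contracts at a singular orbit, so $Y$ is simply connected.

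Since $S^3\setminus P_j$ is simply connected, $\bar x$ and $\bar y$ lift to automorphisms $x_j$ and $y_j$ of the bundle that preserve $\theta_j$. The lifts are unique up to a constant in $S^1$. In the charts $\mathbb C^2$ they are unitary maps, so they extend smoothly to $N_j$.

The set $C_1\setminus P_j$ consists of $p$ arcs, and over each arc $x_j$ rotates the fibers by a constant. At a point of $P_j\cap C_1$, we have $x_j=\mathrm{diag}(\lambda_+,\lambda_-)$ in the chart, where $\lambda_\pm$ are the constants of the two adjacent arcs. This matrix covers a rotation by $2\pi/p$, so $\lambda_+/\lambda_-=\omega^{\pm1}$. As $\bar y$ carries each arc to the next, the commutator $[x_j,y_j]$ is multiplication by a primitive $p$-th root of unity $\zeta_j$. The powers $x_j^p$ and $y_j^p$ are constants as well. We adjust the lifts so that
$$x_j^p=y_j^p=\zeta_j=[x_j,y_j].$$
Then $x=(x_1,\dots,x_d)$ and $y=(y_1,\dots,y_d)$ generate an action of $G_p$ on $Y$ which commutes with $T^d$. The center is generated by $z=(\zeta_1,\dots,\zeta_d)$.

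\begin{lem}
The action of $G_p$ on $Y$ is free.
\end{lem}

\begin{proof}
Suppose that $g\in G_p$ fixes a point over $v\in S^3$. Since $d\ge2$, there is an index $j$ with $v\notin P_j$. The fiber of $N_j$ over $v$ is a circle.

If $g$ has trivial image in $\bar G$, then $g=z^a$ rotates this circle by $\zeta_j^a$, so $g=1$. Otherwise $v$ lies on $C_1$ or $C_2$; by symmetry, let $v\in C_1$. Then $g\in\langle x,z\rangle=\langle x\rangle$. The map $x_j$ rotates the circle by a constant $\lambda$ with $\lambda^p=\zeta_j$. So $\lambda$ has order $p^2$, which is the order of $x$. Again $g=1$.
\end{proof}

\subsection{Step 2: a metric on a four-dimensional quotient}

The subtorus $T'=\{t_1\cdots t_d=1\}$ acts freely on $Y$. Put $N=Y/T'$. Over $S^3\setminus P$, this is a circle bundle with the $G_p$-invariant connection $\theta=\sum\theta_j$ and curvature $F=\sum F_j$. Near $P_j$ it agrees with $N_j$. We now construct a $G_p$-invariant metric with $\Ric>0$ on $N$. The ansatz follows \cite{BNS}, and we include the computation.

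We first need a $\bar G$-invariant function $U$ on $S^3\setminus P$ with $\Delta U>0$ that has the form
$$U=\tfrac12\cot r+\psi(r)$$
near each pole, where $\psi$ is smooth and radial and $\Delta\psi$ is a constant $\kappa>0$. To obtain it, solve $\Delta U_0=\kappa-2\pi\sum_{v\in P}\delta_v$. Near a pole, $U_0$ has the required form up to a harmonic function that vanishes at the pole. Cut this function off between the radii $\sigma$ and $2\sigma$, which changes the Laplacian there by $O(1/\sigma)$. To compensate, add a radial function which is constant near the pole and whose Laplacian is a bump of height $C/\sigma$ supported in $\{\sigma/2\le r\le3\sigma\}$. For $r\ge3\sigma$ we can take it to be $-c\cot r$, where $c=O(\sigma^2)$. Cutting it off at a fixed radius changes the Laplacian by $O(\sigma^2)$, which is less than $\kappa$ for small $\sigma$.

For small $\epsilon>0$, set
$$V=1+\epsilon U,\qquad g=Vg_0+\epsilon^2V^{-1}\theta^2.$$
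In a chart $\mathbb C^2$, with $\varrho=|w|$, this reads
$$g=2rV\,d\varrho^2+\frac{2V\sin^2r}{r}\cdot\frac{\varrho^2}4g_{S^2}+\frac{\epsilon^2}{2rV}\cdot\varrho^2\theta^2.$$
The three coefficients are smooth functions of $\varrho^2$, and all equal $\epsilon$ at the origin. Hence $g$ extends smoothly to $N$.

Let $\eta=\epsilon*F$, and let $e_0$ be the unit vertical vector. The standard formulas for circle bundles \cite[Chapter 9]{Besse} give, with norms and operators taken with respect to $g_0$,
\begin{align*}
\Ric(e_0,e_0)&=\frac{\Delta V}{2V^2}+\frac{|\eta|^2-|dV|^2}{2V^3},\\
\Ric(e_0,\cdot)|_{\mathrm{hor}}&=\pm\tfrac12V^{1/2}*d(V^{-2}\eta),\\
\Ric|_{\mathrm{hor}}&=\Big(2-\frac{\Delta V}{2V}-\frac{|\eta|^2-|dV|^2}{2V^2}\Big)g_0+\frac{\eta\otimes\eta-dV\otimes dV}{2V^2}.
\end{align*}

On a small fixed ball around a pole, $\eta=\pm\epsilon\,d(\frac12\cot r)$, and the mixed term vanishes. There $\psi'=\kappa r/3+O(r^3)$, so
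$$Q:=|\eta|^2-|dV|^2=\epsilon^2\Big(\frac{\psi'}{\sin^2r}-\psi'^2\Big)$$
satisfies $0<Q\le C\epsilon^2/r\le C\epsilon V^2$. Also $\eta\otimes\eta-dV\otimes dV=Q\,dr^2$. Thus $\Ric(e_0,e_0)>0$ and $\Ric|_{\mathrm{hor}}\ge(2-C\epsilon)g_0$ for $r>0$.

Outside these balls, the three components are
$$\tfrac\epsilon2\Delta U+O(\epsilon^2),\qquad O(\epsilon),\qquad2g_0+O(\epsilon).$$
Since $\Delta U$ has a positive lower bound there, $\Ric>0$ for small $\epsilon$.

So $\Ric\ge0$ on $N$, with strict inequality away from the finitely many poles. We finish with a conformal change, as in \cite{Aub}. Let $\varphi$ be an invariant function equal to $\varrho^2$ near the poles. The Ricci tensor of $e^{-2t\varphi}g$ is
$$\Ric_g+t\,(2\nabla^2\varphi+\Delta\varphi\cdot g)+O(t^2).$$
The term linear in $t$ is positive near the poles. For small $t>0$ we obtain an invariant metric $g_N$ with $\Ric>0$.

\subsection{Step 3: lifting the metric}

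This step is an equivariant version of the construction of Gilkey--Park--Tuschmann \cite{GPT}.

\begin{proof}[Proof of Theorem \ref{thm:five}]
By Hodge theory and averaging, the principal $T'$-bundle $Y\to N$ has a $G_p$-invariant connection $(\vartheta^1,\dots,\vartheta^{d-1})$ whose curvature forms $\Omega^a$ are harmonic. These forms are linearly independent, since $b_1(Y)=0$. So the matrix $Q_{ab}=\fint_N\langle\Omega^a,\Omega^b\rangle$ is positive definite. Let $\Psi_{ab}$ be the solution of
$$\Delta\Psi_{ab}=\langle\Omega^a,\Omega^b\rangle-Q_{ab}$$
with mean zero. It is invariant. Consider the invariant metric
$$g_Y=g_N+t^2\sum_{a,b}(\delta_{ab}+t^2\Psi_{ab})\,\vartheta^a\vartheta^b.$$
In an orthonormal frame, its horizontal Ricci curvature is $\Ric_N+O(t^2)$. Its vertical Ricci curvature is
$$-\tfrac{t^2}2\Delta\Psi_{ab}+\tfrac{t^2}2\langle\Omega^a,\Omega^b\rangle+O(t^4)=\tfrac{t^2}2Q_{ab}+O(t^4).$$
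The mixed terms are $O(t^3)$, because the forms $\Omega^a$ are coclosed. Hence $\Ric_{g_Y}>0$ for small $t$.

By Step 1, $M=Y/G_p$ is a closed $n$-manifold with $\pi_1(M)=G_p$. The group $G_p$ is nonabelian of order $p^3$, and its subgroup $\langle x\rangle$ has index $p$. So $J(\pi_1(M))=p$.
\end{proof}

\end{document}
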